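\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\Cohom}{Cohom}
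\DeclareMathOperator{\codim}{codim}

\title[Sharp equivariant Morse index estimates]{Sharp equivariant Morse index estimates for min-max minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act isometrically on a closed Riemannian manifold $M^{n+1}$ with cohomogeneity at least two. We show that the width of every $k$-dimensional $G$-homotopy class is attained by a possibly singular minimal $G$-hypersurface of equivariant Morse index at most $k$, with no further restriction on $n$ or on the orbits. In cohomogeneity at least three, the singular set has dimension at most $n-7$ and every component of higher multiplicity is stable. Hence the index bound holds with multiplicities counted, and positive Ricci curvature forces multiplicity one in all dimensions. If all orbits have codimension between $3$ and $7$, then for a generic $G$-invariant metric the $k$-th equivariant width is the area of a minimal $G$-hypersurface of $G$-index exactly $k$. This confirms a conjecture of T.~Wang for the equivariant widths.
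\end{abstract}

\maketitle

\section{Introduction}

A min-max construction over $k$-parameter families should produce a critical point of Morse index $k$. For the area functional on a closed manifold $M^{n+1}$ with $3\le n+1\le 7$, this was established in three steps. Marques--Neves \cite{MN16} proved the upper bound. Zhou \cite{Zhou} proved multiplicity one for generic metrics, and Marques--Neves \cite{MN21} proved the lower bound under multiplicity one. In higher dimensions the hypersurfaces may be singular. There the upper bound is known without multiplicities \cite{Gaspar,Hiesmayr,Li}, and multiplicity one is known for one-parameter families when $\Ric_M>0$ \cite{Bellettini}.

Suppose now that a compact Lie group $G$ acts on $M$ by isometries, and let $\Cohom(G)$ be the least codimension of an orbit. Equivariant min-max theories were developed by Ketover \cite{Ketover}, Liu \cite{Liu} and T.~Wang \cite{W22}, and Franz \cite{Franz} obtained an index bound for finite groups in dimension three. Under the assumption
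\begin{equation}\label{Eq: codim}
3\le \codim(G\cdot y)\le 7\qquad\text{for all } y\in M,
\end{equation}
Wang \cite[Theorem 1.1]{Windex} showed that the width $\bL(\Pi)$ of a $k$-dimensional $G$-homotopy class $\Pi$ is attained by a minimal $G$-hypersurface with multiplicities, whose support has $\Index_G\le k$. He conjectured in \cite{WRic} that for a generic $G$-invariant metric one obtains multiplicity one, a $G$-invariant unit normal, and $G$-index equal to $k$.

Two recent papers go further for the equivariant widths $\omega_k^G(M)$. Still assuming \eqref{Eq: codim}, Wang \cite{W26} proved multiplicity one for generic metrics and for $\Ric_M>0$, with $\Index_G\le k$. For other metrics he notes that components of higher multiplicity are degenerate stable. Caju, Gaspar and Marx-Kuo \cite{CGM} used the Allen--Cahn equation to treat $2\le\Cohom(G)\le 7$, with no exceptional orbits when $\Cohom(G)=2$. They bound the $G$-index of the regular part without multiplicities, and they obtain multiplicity one for the first width when $\Ric_M>0$ and $\Cohom(G)\ge3$.

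Our first theorem removes these restrictions on the action and counts the multiplicities. We denote by $\reg V$ the set of points near which $\spt\|V\|$ is a smooth embedded hypersurface, and by $\sing V$ the rest of the support. A set of negative dimension is empty.

\begin{theorem}\label{Thm: upper}
Let a compact Lie group $G$ act isometrically on a connected closed Riemannian manifold $M^{n+1}$ with $\Cohom(G)\ge2$. Let $L$ be either the width of a $k$-dimensional $G$-homotopy class or $\omega_k^G(M)$. Then there is a stationary integral $G$-varifold $V$ with $\|V\|(M)=L$ such that
\begin{itemize}
\item[(i)] $\Index_G(V)\le k$;
\item[(ii)] apart from at most $k$ orbits of codimension two, $\sing V$ has Hausdorff dimension at most $n-7$.
\end{itemize}
If $\Cohom(G)\ge3$, write $V=\sum m_i|\Sigma_i|$, where the $\Sigma_i$ are the $G$-components of $\reg V$. Then also
\begin{itemize}
\item[(iii)] if $m_i=1$, then $\Sigma_i$ has a $G$-invariant unit normal;
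\item[(iv)] if $m_i\ge2$, then $\Sigma_i$ is stable, and if in addition $\Sigma_i$ is closed, then its two-sided double cover has a positive Jacobi field;
\item[(v)] $\sum_i m_i\Index_G(\Sigma_i)\le k$, and all $m_i=1$ if $\Ric_M>0$.
\end{itemize}
\end{theorem}

To our knowledge, (iv) and (v) are new in dimensions $n+1\geq 9$ even for trivial $G$. Our second theorem says that the bound in (i) is attained. A $G$-invariant metric is \emph{$G$-bumpy} if no finite cover of a closed embedded minimal $G$-hypersurface has a non-trivial Jacobi field. Such metrics are $C^\infty$-generic among $G$-invariant metrics \cite[Theorem 1.3]{Windex}.

\begin{theorem}\label{Thm: equality}
Suppose that \eqref{Eq: codim} holds and the metric is $G$-bumpy. Then for every $k\ge1$ there is a closed smooth embedded minimal $G$-hypersurface $\Sigma$ with a $G$-invariant unit normal such that
\[ \mH^n(\Sigma)=\omega_k^G(M),\qquad \Index_G(\Sigma)=k. \]
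\end{theorem}

Theorem \ref{Thm: lower} gives the same conclusion for any action with $\Cohom(G)\ge3$, provided the min-max varifold has smooth support. When the support is singular we do not prove a lower bound, and we do not exclude stable singular components of higher multiplicity for generic metrics. In cohomogeneity two, generic multiplicity one fails already for trivial $G$ \cite{MSS}. In cohomogeneity one, closed $G$-hypersurfaces are finite unions of orbits, and we leave this case aside.

\subsection{Widths and phase transitions}
We obtain $V$ as a limit of $G$-invariant solutions of the Allen--Cahn equation. In particular we do not claim that it lies in the critical set of a prescribed min-max sequence. To identify its mass we compare the Allen--Cahn and Almgren--Pitts widths. This was done for trivial $G$ by Guaraco \cite{Guaraco}, Gaspar--Guaraco \cite{GG} and Dey \cite{Dey}, and for $\omega_k^G$ in \cite{CGM}. We give a short proof for every $G$-homotopy class, which needs no discretization.

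\subsection{Jacobi fields on singular limits}
The main ingredient involves no group action. Let $L_\Sigma=\Delta_\Sigma+|A|^2+\Ric(\nu,\nu)$ act on functions on a minimal hypersurface $\Sigma$. This makes sense also when $\Sigma$ is one-sided.

\begin{theorem}\label{Thm: Jacobi}
Let $u_j$ be solutions of the Allen--Cahn equation on a closed manifold of any dimension, with $\eps_j\to0$, bounded energy, and limit varifold $V$. Let $\Sigma$ be a connected open subset of $\reg V$ on which the multiplicity is at least two. Suppose each point of $\Sigma$ has a neighborhood in which $u_j$ is stable for all large $j$. Then $L_\Sigma\phi=0$ has a positive solution on $\Sigma$.
\end{theorem}

For closed limits in $3$-manifolds this is due to Chodosh--Mantoulidis \cite{CM}. Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW} recently proved a sheeting theorem for stable solutions, and deduced positive Jacobi fields and multiplicity one for smooth closed limits beyond dimension three. We claim no novelty for Theorem \ref{Thm: Jacobi} in those cases. We need it on the incomplete regular part of a singular limit.

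Our proof uses neither a sheeting theorem nor a classification of entire solutions. Stability bounds the mean curvature of the level sets by $C\eps$ in $L^1$, while the distance between two layers is much larger than $\eps$. So it suffices to linearize the minimal surface equation in $L^1$. We control the places where a level set is not graphical by a tangential stability inequality, of the kind used by Florit-Simon and Serra \cite{FS}. The layers may be much closer to each other than to $\Sigma$, so we linearize around a nearby minimal graph, in the spirit of Almgren's center manifold.

\subsection{Outline}
Section \ref{Sec: prelim} fixes notation and states the results we quote. Section \ref{Sec: minmax} compares the widths and produces the solutions, whose limits are studied in Section \ref{Sec: compactness}. Theorem \ref{Thm: Jacobi} is proved in Section \ref{Sec: Jacobi}, and Theorems \ref{Thm: upper} and \ref{Thm: equality} in Section \ref{Sec: index}. The appendix constructs the foliations used in Section \ref{Sec: minmax}.

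\section{Preliminary}\label{Sec: prelim}

Throughout, $M$ is connected and closed, $\Cohom(G)\ge2$, and $K>0$ is a constant with $\Ric_M>-K$. The prefix ``$G$-'' means $G$-invariant. A \emph{$G$-component} of a $G$-set is the $G$-orbit of a connected component.

\subsection{Notations in geometric measure theory}
We use the definitions of \cite[\S2, \S4]{Windex}. Let $\C^G(M)$ be the space of $G$-sets of finite perimeter, modulo null sets, and let $\mathcal Z_n^G(M;\mZ_2)$ be the space of their mod $2$ boundaries. In the flat topology $\partial:\C^G(M)\to\mathcal Z^G_n(M;\mZ_2)$ is a double cover, with involution $\Omega\mapsto M\setminus\Omega$. We say $\Omega_i\to\Omega$ \emph{strictly} if $\Omega_i\to\Omega$ in $L^1$ and $\Per(\Omega_i)\to\Per(\Omega)$. By Reshetnyak's theorem, this corresponds to convergence of the boundaries in the $\mathbf F$-metric.

Let $X$ be a finite cubical complex of dimension $k$. A \emph{$k$-dimensional $G$-homotopy class} $\Pi$ is a class of $\mathbf F$-continuous maps $X\to\mathcal Z_n^G(M;\mZ_2)$ under flat-continuous homotopies. Its width $\bL(\Pi)$ is the infimum over $\Pi$ of the maximal mass.

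A map in $\Pi$ pulls $\partial$ back to a double cover $\tX\to X$, whose isomorphism type depends only on $\Pi$. The map lifts to a strictly continuous family $\{\Omega_x\}_{x\in\tX}$ which is \emph{odd}, meaning $\Omega_{-x}=M\setminus\Omega_x$. Any two odd families are joined by the odd $L^1$-continuous homotopy $(\Omega_x'\cap\{f_0<s\})\cup(\Omega_x\setminus\{f_0<s\})$, with $f_0$ from Lemma \ref{Lem: foliation}. Hence $\bL(\Pi)$ equals
\[ \bL(\tX):=\inf\Big\{\max_x\Per(\Omega_x):\ \{\Omega_x\}_{x\in \tX}\subset\C^G(M)\text{ odd and strictly continuous}\Big\}. \]
The width $\omega_k^G(M)$ is the infimum of $\bL(\tX)$ over the double covers with $w_1(\tX)^k\neq0$ in $H^k(X;\mZ_2)$. By restricting to the $k$-skeleton, one may take $\dim X=k$ here.

\subsection{Equivariant variations}
For a stationary varifold $V$ and a vector field $Z$ with flow $\varphi_s$, put $\delta^2V(Z)=\frac{d^2}{ds^2}\big|_{s=0}\|(\varphi_s)_\#V\|(M)$. This quadratic form depends only on the values of $Z$ and its tangential derivatives $V$-almost everywhere.

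\begin{definition}
For a stationary $G$-varifold $V$, $\Index_G(V)$ is the maximal dimension of a space of smooth $G$-vector fields on $M$ on which $\delta^2V$ is negative definite. For a minimal $G$-hypersurface $\Sigma$, possibly not closed, $\Index_G(\Sigma)$ is defined in the same way using compactly supported normal $G$-vector fields on $\Sigma$.
\end{definition}

Thus $\Index_G(\reg V)\le\Index_G(V)$. If $\sing V=\emptyset$, both equal the $G$-index of the support as defined in \cite{Windex}. We write $\Index$ and $\Nul$ for the index and nullity without symmetry. If $-L_\Sigma\ge0$ on compactly supported functions, then $\Sigma$ is stable by Kato's inequality.

\subsection{The Allen--Cahn equation}
Let $W(u)=\frac12(1-u^2)^2$ for $|u|\le2$. Extend $W$ to an even smooth function, with $W'>0$ on $(1,\infty)$, which is quadratic for large $|u|$. Put $\sigma=\int_{-1}^1(1-s^2)\,ds$ and
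\[ E_\eps(u)=\int_M e,\qquad e=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad Q_u(\varphi)=\int_M\eps|\nabla\varphi|^2+\frac{W''(u)}{\eps}\varphi^2. \]
Critical points of $E_\eps$ solve $\eps^2\Delta u=W'(u)$. They satisfy $|u|\le1$ and $|\nabla^iu|\le C_i\eps^{-i}$. Stability, $\Index(u)$ and $\Nul(u)$ refer to $Q_u$, and a subscript $G$ restricts $Q_u$ to $G$-functions. We write
\[ p=1-u^2,\qquad b=p^2-\eps^2|\nabla u|^2,\qquad \Lambda_\eta=\{p\ge\eta\},\qquad\Lambda=\Lambda_{1/3}. \]
Where $\nabla u\ne0$, let $\nu=\nabla u/|\nabla u|$ and $T=\nu^\perp$. Let $A$ and $H=\Div\nu$ be the second fundamental form and mean curvature of the level sets. Since $e=\eps|\nabla u|^2+b/2\eps$, the first inner variation of a solution reads
\begin{equation}\label{Eq: stress}
\int_M \eps|\nabla u|^2\Div_TZ+\frac b{2\eps}\Div Z=0\qquad\text{for all vector fields } Z.
\end{equation}

We quote four results. In them, $u_j$ are solutions with $\eps_j\to0$ and bounded energy.

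\begin{itemize}
\item[(A1)] (\cite[Theorem 1, \S3]{HT}, \cite[Appendix B]{Guaraco}.) Along a subsequence, the varifolds with weight $\sigma^{-1}\eps_j|\nabla u_j|^2$ and tangent plane $T$ converge to a stationary integral varifold $V$, and $b/\eps_j\to0$ in $L^1$. Off $\spt\|V\|$, $u_j$ converges locally uniformly to a function $u_\infty$ with values $\pm1$. The multiplicity is odd almost everywhere on $\partial^*\{u_\infty=1\}$ and even almost everywhere else. The monotonicity formula and the gradient bound give $\int_{B_r(y)}e\ge c\,r^{n+1}$ for $y\in\Lambda_{1/6}$, $r\le r_0$ and large $j$.
\item[(A2)] (\cite{TW}; see \cite{Guaraco,Hiesmayr} for manifolds.) If the $u_j$ are stable in an open set $U$, then $\dim(\sing V\cap U)\le n-7$ and $-L_{\reg V}\ge0$ in $U$.
\item[(A3)] (\cite[Theorem 18.1]{Wic}.) Let $n\ge2$. If a stationary integral $n$-varifold in $U$ has stable regular part and $\mH^{n-1}$-null singular set, then its singular set has dimension at most $n-7$.
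\item[(A4)] (\cite[Theorem 1.9]{CM}, valid in all dimensions.) If $V$ is a closed smooth embedded hypersurface $\Sigma$ with multiplicity one, then $\Index(u_j)+\Nul(u_j)\le\Index(\Sigma)+\Nul(\Sigma)$ for large $j$.
\end{itemize}

The first inequality below is a Riemannian form of Modica's estimate \cite{Modica}.

\begin{lemma}\label{Lem: Modica}
Let $u$ be a solution with $E_\eps(u)\le E_0$ and $K\eps^2\le\frac12$. Then $b\ge-K\eps^2p$ and $\int_Mp\le C\eps$. Moreover, for every $C^2$ function $\psi\ge0$,
\begin{equation}\label{Eq: tail}
\int_M\psi\, e\le \frac C\eps\int_\Lambda\psi+C\eps^2\sup|\Delta\psi|.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $\eps=1$ and $\Ric>-\eta$, where $\eta=K\eps^2$. Let $F(u)=p^2+\eta p$ and $P=|\nabla u|^2-F(u)$. At a positive maximum of $P$ we have $\nabla u\ne0$, and $\nabla P=0$ gives $|\nabla^2u|^2\ge F'^2/4$. By Bochner's formula,
\[ \Delta P> F'\,(F'/2-W')+(2W''-F''-2\eta)|\nabla u|^2=\eta u^2(4p+2\eta)\ge0 \]
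at that point, which is impossible. So $b\ge-K\eps^2p$ in the original scale, and therefore $e\le (p+K\eps^2)p/\eps$. A direct computation gives
\begin{equation}\label{Eq: p}
\eps^2\Delta p=W''(u)\,p+2b,\qquad W''(u)=4-6p.
\end{equation}
Hence $p\le\eps^2\Delta p+C\chi_\Lambda$. Integrating gives $\int p\le C\operatorname{Vol}(\Lambda)\le C\eps$. Integrating against $\psi$ then gives \eqref{Eq: tail}.
\end{proof}

\section{Equivariant min-max theory}\label{Sec: minmax}

Let $H^1_G(M)$ be the space of $G$-functions in $H^1(M)$. Define $\bL_\eps(\tX)$ as the infimum of $\max_xE_\eps(u_x)$ over continuous maps $\tX\to H^1_G(M)$ with $u_{-x}=-u_x$.

\subsection{Comparison of the widths}

\begin{proposition}\label{Prop: sets to functions}
$\limsup_{\eps\to0}\bL_\eps(\tX)\le\sigma\bL(\tX)$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the standard Gaussian distribution function and $\varphi=\Phi'$. For $\Omega\in\C^G(M)$ other than $\emptyset$ and $M$, put $v=\exp(s\Delta)\chi_\Omega$ and $w=\Phi^{-1}(v)$. We first recall two estimates of Bakry--Ledoux \cite{BL}.

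We have $\partial_sw=\Delta w-w|\nabla w|^2$. So $P=|\nabla w|^2$ satisfies
\[ \partial_sP\le\Delta P-2w\langle\nabla w,\nabla P\rangle+2KP-2P^2, \]
and the maximum principle gives $P\le K/(1-\exp(-2Ks))$. Also $\frac d{ds}\int\varphi(w)=\int\langle\nabla w,\nabla v\rangle$, and $\int|\nabla v|\le \exp(Ks)\Per(\Omega)$. At time $s=\eps^2/2$ we obtain, uniformly in $\Omega$,
\begin{equation}\label{Eq: BL}
\eps|\nabla w|\le1+o(1),\qquad \eps^{-1}\int_M\varphi(w)\le(1+o(1))\Per(\Omega).
\end{equation}

Given $\delta>0$, choose a smooth odd $q:\R\to[-1,1]$, equal to $1$ near $+\infty$, such that $a=\frac12q'^2+W(q)$ has $\int_\R a<\sigma+\delta$. Choose $B$ with $a\le B\varphi$. Put $u_\Omega=q(w)$, $u_M=1$ and $u_\emptyset=-1$. Since $q\circ\Phi^{-1}$ is smooth on $[0,1]$, the map $\Omega\mapsto u_\Omega\in H^1_G(M)$ is odd and $L^1$-continuous. By \eqref{Eq: BL},
\begin{equation}\label{Eq: crude}
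E_\eps(u_\Omega)\le(1+o(1))\,\eps^{-1}\int_M a(w)\le(B+o(1))\Per(\Omega).
\end{equation}

Now let $\Omega_j\to\Omega$ strictly and $\eps_j\to0$. For each $r\in\R$, the sets $\{w_j>r\}$ converge to $\Omega$ in $L^1$. The coarea formula, \eqref{Eq: BL} and Fatou's lemma give
\[ \liminf_j\ \eps_j^{-1}\int_M(B\varphi-a)(w_j)\ge\Per(\Omega)\int_\R(B\varphi-a). \]
Subtracting this from $B$ times the second inequality of \eqref{Eq: BL}, we get $\limsup_j E_{\eps_j}(u_{\Omega_j})\le(\sigma+\delta)\Per(\Omega)$. The proposition follows because $\tX$ is compact.
\end{proof}

\begin{proposition}\label{Prop: functions to sets}
Given $k$ and $E_0$, we have $\sigma\bL(\tX)\le\bL_\eps(\tX)+o(1)$ as $\eps\to0$, uniformly over all $\tX$ of dimension at most $k$ with $\bL_\eps(\tX)<E_0$.
\end{proposition}

\begin{proof}
Fix $\delta>0$ and $0<a_0<\dots<a_k<1$, and put $\sigma'=\int_{-a_0}^{a_0}(1-s^2)\,ds$. Take an odd family $u_x$ with maximal energy $E<\min\{E_0,\bL_\eps(\tX)+\delta\}$. After truncation and a short heat flow, the $u_x$ are smooth, satisfy $|u_x|\le1$, and depend continuously on $x$ in $C^1$.

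Triangulate $X$ and lift the triangulation to $\tX$. For an $i$-simplex $\alpha$, let $u_\alpha$ be the function at its barycenter, and set
\[ \C_\alpha=\big\{\Omega\in\C^G(M):\ \{u_\alpha>a_i\}\subset\Omega\subset\{u_\alpha\ge-a_i\}\big\}. \]
If the triangulation is fine enough, then $\C_{\alpha'}\subset\C_\alpha$ for every face $\alpha'$ of $\alpha$. Let $U_\alpha$ minimize perimeter in $\C_\alpha$, with $U_{-\alpha}=M\setminus U_\alpha$. Since $\int(1-u_\alpha^2)|\nabla u_\alpha|\le E$, the coarea formula gives $\Per(U_\alpha)\le E/\sigma'$.

Fix a cut-off $\zeta\in C_c^\infty(-1,1)$ equal to $1$ on $[-a_k,a_k]$. Then $\int\zeta(u_\alpha)\le C\eps$ and $\int|\nabla\zeta(u_\alpha)|\le C$, with $C$ depending only on $\zeta$ and $E_0$. So for small $\eps$, Lemma \ref{Lem: foliation} provides for each pair $\pm\alpha$ a function $f_\alpha=f_{\lambda(\alpha)}$ such that
\begin{equation}\label{Eq: small slices}
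\mH^n(\{f_\alpha=s\}\cap\{|u_\alpha|\le a_k\})<\delta\qquad\text{for all } s.
\end{equation}
We choose the $\lambda(\alpha)$ distinct for distinct pairs, and such that each level set of $f_\alpha$ meets each $\partial^*U_{\alpha'}$ in an $\mH^n$-null set.

We construct an odd strictly continuous family $\Omega_x$ by induction over the skeleta. On an $i$-simplex $\alpha$ it will have three properties:
\begin{itemize}
\item $\Omega_x\in\C_\alpha$;
\item $\Per(\Omega_x)\le E/\sigma'+2i\delta$;
\item up to a null set, $\partial^*\Omega_x$ lies in the union of the sets $\partial^*U_{\alpha'}$ and of finitely many level sets of the functions $f_{\alpha'}$, where $\alpha'\subset\alpha$.
\end{itemize}
At a vertex $\alpha$ we take $U_\alpha$. Suppose the family is defined on $\partial\alpha$. Write $[U,\Omega]_s=(U\cap\{f_\alpha<s\})\cup(\Omega\setminus\{f_\alpha<s\})$. For $U=U_\alpha$ and $\Omega=\Omega_x$ with $x\in\partial\alpha$, neither perimeter measure charges a level set of $f_\alpha$. So the one-sided traces on each level set agree, and
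\[ \Per[U,\Omega]_s=\Per(U;\{f_\alpha<s\})+\Per(\Omega;\{f_\alpha>s\})+\int_{\{f_\alpha=s\}}|\chi_U-\chi_\Omega|. \]
The last term is less than $\delta$ by \eqref{Eq: small slices}. Hence $\Per[U,\Omega]_s+\Per[\Omega,U]_s\le\Per(U)+\Per(\Omega)+2\delta$. Both sets on the left lie in $\C_\alpha$, so the minimality of $U$ gives $\Per[U,\Omega]_s\le\Per(\Omega)+2\delta$.

The same formula shows that
\begin{multline*}
\Per[U,\Omega_x]_s+\Per[M\setminus U,\Omega_x]_s\\
=2\Per(U;\{f_\alpha<s\})+2\Per(\Omega_x;\{f_\alpha>s\})+\mH^n(\{f_\alpha=s\}).
\end{multline*}
The right side is continuous in $(x,s)$, and both terms on the left are lower semicontinuous. So both are continuous. Thus $[U_\alpha,\Omega_x]_s$ is a strictly continuous contraction of the family on $\partial\alpha$ to $U_\alpha$. It defines the extension over $\alpha$, and we use the complements over $-\alpha$.

We conclude that $\bL(\tX)\le E/\sigma'+2k\delta$. Finally take $\delta$ small and $a_0$ close to $1$.
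\end{proof}

Let $c_{k,\eps}$ be the infimum of $\bL_\eps(\tX)$ over the $k$-dimensional covers with $w_1(\tX)^k\ne0$. The sets $\{\sum_{i=0}^kx_if_0^{\,i}>0\}$, $x\in S^k$, form an odd $L^1$-continuous family with bounded perimeter. By \eqref{Eq: crude}, $c_{k,\eps}$ stays bounded as $\eps\to0$. The two propositions therefore give
\begin{equation}\label{Eq: widths}
\lim_{\eps\to0}\bL_\eps(\tX)=\sigma\bL(\Pi),\qquad\lim_{\eps\to0}c_{k,\eps}=\sigma\,\omega_k^G(M)<\infty.
\end{equation}

\subsection{Min-max solutions}

\begin{proposition}\label{Prop: solutions}
Let $\tX$ come from a $k$-dimensional $G$-homotopy class, and let $\eps$ be small. There is a $G$-invariant solution with $E_\eps(u)=\bL_\eps(\tX)$ and $\Index_G(u)\le k$. There is also one with $E_\eps(u)=c_{k,\eps}$ and $\Index_G(u)\le k\le\Index_G(u)+\Nul_G(u)$.
\end{proposition}

\begin{proof}
This is classical critical point theory \cite[Chapter 10]{Gh}, applied as in \cite{GG,Dey,CGM}. We recall the argument. On $H^1_G(M)$ the functional $E_\eps$ is even and $C^2$, satisfies the Palais--Smale condition, and has Fredholm Hessians of finite index. Its critical points are solutions, by averaging test functions over $G$. By \eqref{Eq: widths} the level $c$ in question is below $E_\eps(0)$, so we may work on $(H^1_G(M)\setminus\{0\})/\pm$.

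The asserted inequalities pass to limits. By the Marino--Prodi perturbation method we may thus assume that the critical points at level $c$ are non-degenerate. For small $\delta$, the set $\{E_\eps\le c+\delta\}$ is then obtained from $\{E_\eps\le c-\delta\}$, up to homotopy, by attaching cells whose dimensions are their indices. In the first case some cell has dimension at most $k$, since otherwise a map from $X$ could be pushed below $c$. In the second case $w_1^k$ is non-zero on the larger set and zero on the smaller. So the relative group $H^k$ is non-zero, and some cell has dimension $k$.
\end{proof}

\section{Compactness theorem}\label{Sec: compactness}

We follow Guaraco \cite{Guaraco} and Hiesmayr \cite{Hiesmayr} for the regularity, and Le \cite{Le} and Gaspar \cite{Gaspar} for the second variation. See also \cite{CGM}.

\begin{theorem}\label{Thm: compactness}
Let $u_j$ be $G$-invariant solutions with $\eps_j\to0$, bounded energy and $\Index_G(u_j)\le k$. After passing to a subsequence, the limit $V$ satisfies Theorem \ref{Thm: upper}(i)(ii). Moreover, there is a union $\mY$ of at most $k$ orbits such that each point outside $\mY$ has a neighborhood in which $u_j$ is stable for all large $j$.
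\end{theorem}

\begin{proof}
For a test function $\varphi$, the $G$-function $\bar\varphi=(\int_G\varphi^2\circ g\,dg)^{1/2}$ satisfies $Q_{u_j}(\bar\varphi)\le Q_{u_j}(\varphi)$ by the Cauchy--Schwarz inequality. Here $dg$ is the Haar probability measure. Hence $u_j$ cannot be unstable in each of $k+1$ disjoint open $G$-sets.

Suppose that along some subsequence $u_j$ is unstable in tubes that shrink to an orbit. Then we pass to that subsequence and put the orbit in $\mY$. This can happen for at most $k$ orbits, which proves the last statement. By (A2), $\dim(\sing V\setminus\mY)\le n-7$.

Let $O\subset\mY\cap\sing V$ be an orbit of codimension at least $3$. There is $r>0$ such that, for every $s\in(0,r)$, infinitely many $u_j$ are stable in $\{s<\operatorname{dist}(\cdot,O)<r\}$. Otherwise we would find $k+1$ disjoint annuli in which $u_j$ is unstable for all large $j$. By (A2), $\reg V$ is stable in the $r$-tube around $O$. Since $\mH^{n-1}(O)=0$, (A3) applies in this tube. This proves (ii).

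Let $Z$ be a vector field with flow $\varphi_s$. Let $J_s$ be the Jacobian of $\varphi_s$, and let $a_s$ be the norm of the covector $\langle\nu,d\varphi_s^{-1}(\cdot)\rangle$. Then
\[ E_\eps(u\circ\varphi_s^{-1})=\int_M\Big(\frac\eps2|\nabla u|^2a_s^2+\frac{p^2}{2\eps}\Big)J_s,\qquad \|(\varphi_s)_\#V\|(M)=\int a_sJ_s\,dV. \]
We differentiate twice at $s=0$ and use (A1). Since $\frac12(a_s^2+1)=a_s+\frac12(a_s-1)^2$ and $\partial_sa_s|_{s=0}=-\langle\nabla_\nu Z,\nu\rangle$, we get
\begin{equation}\label{Eq: second variation}
\lim_{j\to\infty}\sigma^{-1}Q_{u_j}(\langle Z,\nabla u_j\rangle)=\delta^2V(Z)+\int\langle\nabla_\nu Z,\nu\rangle^2\,dV.
\end{equation}

Suppose $\delta^2V$ is negative definite on a finite-dimensional space of $G$-vector fields. Take a $G$-invariant cut-off $\zeta\in C_c^\infty(\reg V)$, and let $t$ be a local signed distance to $\reg V$. Replace each $Z$ by $Z'=Z-\zeta\langle\nabla_\nu Z,\nu\rangle\,t\nabla t$, where the coefficient is extended along short normal segments and cut off in $|t|$. This operation is linear, and it preserves $G$-invariance and $\delta^2V$. It multiplies the last integrand in \eqref{Eq: second variation} by $(1-\zeta)^2$.

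Since $\|V\|(\sing V)=0$, we can choose $\zeta$ so that the right side of \eqref{Eq: second variation} is negative definite on the fields $Z'$. The functions $\langle Z',\nabla u_j\rangle$ are $G$-invariant, so the space has dimension at most $k$. This proves (i).
\end{proof}

\section{Jacobi fields on limits of higher multiplicity}\label{Sec: Jacobi}

In this section we assume the hypotheses of Theorem \ref{Thm: Jacobi}. Let $m\ge2$ be the multiplicity on $\Sigma$. We drop the index $j$ and always take $j$ large.

Fix a point of $\Sigma$ and a small constant $\delta_0=\delta_0(n)$. After multiplying the metric by a large constant, we have Fermi coordinates $(x,t)\in B_3\times(-3,3)\subset\R^n\times\R$ around this point with the following properties. The metric is $\delta_0$-close to the Euclidean one in $C^{10}$, the solution $u$ is stable, and $V=m|B_3\times\{0\}|$. Put $C_r=B_r\times(-1,1)$ and $\nu_t=\langle\nu,\partial_t\rangle$. By (A1), on compact subsets of the chart each $\Lambda_\eta$ lies in $\{|t|\le o(1)\}$.

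For $x\in B_2$, let $h^+(x)$ and $h^-(x)$ be the largest and the smallest $t\in(-1,1)$ with $(x,t)\in\Lambda$. Both are $0$ if there is no such $t$. Define
\[ h=h^+-h^-\ge0,\qquad\gamma=\eps+\int_{B_{1/2}}h\,dx. \]
Then $\gamma\to0$. We will show that a subsequence of $h/\gamma$ converges to a positive solution of $L_\Sigma\phi=0$.

\subsection{Mean curvature of the level sets}
We begin by testing stability with $p$. For related recent work on stable solutions, see \cite{CFFFS,LLW}.

\begin{lemma}\label{Lem: H}
We have $\displaystyle\int_{C_2}p|b|\le C\eps^3$ and $\displaystyle\int_{\Lambda\cap C_2}|H||\nabla u|\le C\eps$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cut-off supported in the chart and equal to $1$ near $\overline{C_2}$. By \eqref{Eq: p},
\[ 0\le Q_u(\zeta p)=\eps\int p^2|\nabla\zeta|^2-\frac2\eps\int\zeta^2pb. \]
Since $\int p^2\le C\eps$ and $b\ge-K\eps^2p$, we get $\int\zeta^2p|b|\le C\eps^3$. Testing with $\zeta|\nabla u|$ gives the Sternberg--Zumbrun bound $\eps\int\zeta^2|\nabla\nu|^2|\nabla u|^2\le C$.

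We claim that there is $c>0$ such that, for all $y\in\Lambda\cap C_2$,
\begin{equation}\label{Eq: local H}
\int_{B_{c\eps}(y)}|H||\nabla u|\le C\int_{B_{2c\eps}(y)}\eps^{-2}p|b|+\eps^2(1+|\nabla\nu|^2)|\nabla u|^2.
\end{equation}
Summing over a cover with bounded overlap then proves the lemma.

Take $c$ so small that $p\ge\frac16$ on $B_{2c\eps}(y)$. Suppose first that $\eps|\nabla u(y)|\le\frac14$. Then $b(y)\ge\frac19-\frac1{16}$, so $b\ge\frac1{40}$ on the ball if $c$ is small. In this case \eqref{Eq: local H} follows from $|H||\nabla u|\le C|\nabla^2u|\le C\eps^{-2}$.

Otherwise $\eps|\nabla u|\ge\frac18$ on the ball. Rescale so that $\eps=1$. Then $\langle\nabla b,\nu\rangle=2|\nabla u|^2H$. Bochner's formula gives $\Delta b=2(\Delta u)^2-2|\nabla^2u|^2-2\Ric(\nabla u,\nabla u)$, which can be written as
\[ \Delta b-\frac{2W'(u)}{|\nabla u|^2}\langle\nabla u,\nabla b\rangle=-2|\nabla u|^2\big(H^2+|A|^2+2|\nabla_\nu\nu|^2+\Ric(\nu,\nu)\big). \]
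The coefficients on the left are bounded in $C^2$. By the interior $W^{1,1}$ estimate, $\|\nabla b\|_{L^1(B_c)}$ is bounded by a constant times the $L^1(B_{2c})$ norms of $b$ and of the right side. Scaling back gives \eqref{Eq: local H}.
\end{proof}

\subsection{Transitions along vertical lines}
Let $0<\eta\le\frac13$ and $x\in B_2$. We call a component of $\Lambda_\eta\cap(\{x\}\times(-1,1))$ \emph{clean} if $\eps|\partial_tu|>0.9\,p$ at all of its points. Let $N_\eta(x)$ be the number of clean components, and put
\[ D_\eta(x)=\eps^{-1}\big|\{t\in(-1,1):\ p\ge\eta/2\text{ and }\eps|\partial_tu|\le0.95\,p\text{ at }(x,t)\}\big|. \]

\begin{lemma}\label{Lem: lines}
For each fixed $\eta$ the following hold.
\begin{itemize}
\item[(a)] A clean component has length at most $C_\eta\eps$. On it $|\nu_t|>\frac12$, and $u$ moves strictly monotonically between $\pm\sqrt{1-\eta}$.
\item[(b)] The other components have total length at most $C_\eta\eps D_\eta(x)$. There are none if $D_\eta(x)<c_\eta$.
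\item[(c)] $\int_{B_2}D_\eta\to0$.
\item[(d)] The mean of $N_\eta$ over $B_1$, with respect to the area of $\Sigma$, is at least $m-C\eta-o(1)$, where $C$ does not depend on $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{Lem: Modica}, $\eps|\nabla u|\le1.01\,p$ on $\Lambda_{\eta/2}$. Since $|u|\le1$, every vertical interval of length $3\eps/\eta$ in $\Lambda_\eta$ contains a point where $\eps|\partial_tu|\le0.9\,p$. This gives (a). It also shows that every point of a component which is not clean is within $3\eps/\eta$ of such a point. By the derivative bounds, each such point is the center of an interval of length $c_\eta\eps$ counted by $D_\eta$. This gives (b).

On the set counted by $D_\eta$ we have
\begin{equation}\label{Eq: defect}
b+\eps^2\big(|\nabla u|^2-(\partial_tu)^2\big)=p^2-\eps^2(\partial_tu)^2\ge c_\eta.
\end{equation}
By (A1), the left side is $o(\eps)$ in $L^1(C_2)$. This gives (c).

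By (A1) again, $\int_{C_1}p|\partial_tu|\to m\sigma\mH^n(B_1\times\{0\})$. The region $\{p<\eta\}$ contributes at most $C\eta+o(1)$, because $p|\nabla u|\le e\le(p+K\eps^2)p/\eps$ and $\int p\le C\eps$. The components which are not clean contribute $o(1)$, by (b) and (c). On a clean component $\int p|\partial_tu|\,dt\le\sigma$. This gives (d).
\end{proof}

\subsection{Improving the reference graph}
Write the area of the graph $t=v(x)$ as $\int F(x,v,\nabla v)\,dx$, where $F=F(x,v,q)$. Let $\mathcal M(v)=\Div F_q-F_v$. Up to sign and a factor close to $1$, this is the mean curvature of the graph. Let $\mathcal L_f$ be the linearization of $\mathcal M$ at $f$. It is formally self-adjoint, and $\mathcal L_0$ is a positive function times $L_\Sigma$.

We call $(f,R)$ \emph{admissible} if $\frac32\le R\le2$, $\mathcal M(f)=0$ in $B_R$, and $\|f\|_{C^{5,1/2}(B_R)}\le\delta_0$. The operator $\mathcal L_f$ is then a small perturbation of the Laplacian. Define the excess
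\[ \mE(f,R)=\int_{C_R}(t-f(x))^2\,e. \]
Given $0<\rho\le\frac1{100}$, we write $a\lesssim a'$ if $a\le C\rho^{-\kappa}a'$, where $C$ and $\kappa$ do not depend on $j$, $f$, $R$ or $\rho$. Let $\alpha=1/(n+3)$.

\begin{proposition}\label{Prop: step}
There are $c_0,\kappa_0>0$ such that the following holds. Let $(f,R)$ be admissible, and suppose $\beta:=\mE(f,R)+\eps\le c_0\rho^{\kappa_0}$. Then:
\begin{itemize}
\item[(i)] There is $s\in(-\frac12,\frac12)$ such that, for all $x\in B_1$ outside a set of measure $\lesssim\beta$, the vertical line over $x$ meets $\{u=s\}\cap C_1$ at least twice.
\item[(ii)] On $B_{R-4\rho}$ there is a solution of $\mathcal L_fw=0$ with $\|h-w\|_{L^1}\lesssim\beta$ and $\sup|w|\lesssim\beta+\gamma$.
\item[(iii)] On $B_{R-4\rho}$ there is a solution of $\mathcal M(f')=0$ with $\|f'-f\|_{C^{5,1/2}}\lesssim\beta^{1/2}$ and
\[ \mE(f',R-5\rho)\lesssim(\beta+\gamma)^{1+\alpha}. \]
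\end{itemize}
\end{proposition}

\begin{proof}
We choose $c_0$ and $\kappa_0$ so that the finitely many quantities below which are $\lesssim\beta^\alpha$ are much smaller than $\rho$. Put $r=R-2\rho$.

\smallskip
\noindent{\bf Step 1: height and tilt.}
Let $(x,t)\in\Lambda_{1/6}\cap C_{R-\rho}$ and $d=|t-f(x)|$. The lower bound in (A1), applied on the ball of radius $\rho d/4$, gives $\mE(f,R)\ge c\,d^2(\rho d)^{n+1}$. Hence
\begin{equation}\label{Eq: height}
|t-f|\lesssim\beta^\alpha\qquad\text{on }\Lambda_{1/6}\cap C_{R-\rho}.
\end{equation}

Let $(z,\tau)$ be Fermi coordinates of the graph of $f$, where $z$ is the $x$-coordinate of the foot point. We use them in $\{|z|<R-\rho,\ |\tau|<\rho/4\}\subset C_R$. There $|\tau|$ is comparable to $|t-f|$, and the metric coefficients are bounded in $C^3$. Since the graph is minimal,
\[ |\Delta\tau|+|\partial_z\Delta\tau|\le C|\tau|. \]
Let $\xi=(\partial_{z_1}u,\dots,\partial_{z_n}u)$, with Euclidean norm $|\xi|$. This norm is comparable to $|\nabla u||\nabla^T\tau|$, where $\nabla^T$ is the gradient along $T$. In this step and the next we use two nested cut-offs of the form $\zeta=\zeta_1(z)\zeta_2(\tau)$. By \eqref{Eq: height}, the inner one can be taken equal to $1$ on $\Lambda_{1/6}\cap C_r$.

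Take $Z=\zeta^2\tau\nabla\tau$ in \eqref{Eq: stress}, with the outer cut-off. Since $|\nabla^2\tau(\nu,\nu)|\le C|\nabla^T\tau|^2$, we have
\[ \Div_TZ\ge\tfrac12\zeta^2|\nabla^T\tau|^2-C\rho^{-2}\tau^2,\qquad \Div Z=\zeta^2(1+\tau\Delta\tau)+O(\rho^{-2}\tau^2). \]
Now use $|b|/2\eps\le e$, $b\ge-K\eps^2p$ and $\int p\le C\eps$. We obtain
\begin{equation}\label{Eq: tilt}
\eps\int\zeta^2|\xi|^2\lesssim\beta.
\end{equation}

Let $D=D_{1/3}$. Since $|\nabla\tau-\partial_t|\le C\delta_0$, inequality \eqref{Eq: defect} holds on the set counted by $D$ with $\partial_\tau$ in place of $\partial_t$. So $|b|+\eps^2|\xi|^2\ge c$ there. Lemma \ref{Lem: H} and \eqref{Eq: tilt} give
\begin{equation}\label{Eq: D}
\int_{B_r}D\lesssim\beta.
\end{equation}

\smallskip
\noindent{\bf Step 2: curvature of the steep part.}
Write $\Delta=\partial_\tau^2+(\Delta\tau)\partial_\tau+g^{il}\partial_i\partial_l+c^i\partial_i$, where the indices refer to $z$. Differentiating the equation in $z_a$ gives
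\[ \Delta\xi_a-\eps^{-2}W''(u)\xi_a=-(\partial_a\Delta\tau)\,\partial_\tau u-(\partial_ag^{il})\,\partial_i\xi_l-(\partial_ac^i)\,\xi_i. \]
Let $\theta=\xi/|\xi|$ where $\xi\ne0$; terms containing $\theta$ are taken to be zero elsewhere. Let $\zeta$ be the inner cut-off. We have $\sum_aQ_u(\zeta\xi_a)=Q_u(\zeta|\xi|)+\eps\int\zeta^2|\xi|^2|\nabla\theta|^2$, and $Q_u(\zeta|\xi|)\ge0$. Therefore
\begin{multline*}
\int\zeta^2|\xi|^2|\nabla\theta|^2\le\int|\nabla\zeta|^2|\xi|^2+C\int\zeta^2\big(|\xi|^2+\tau^2|\nabla u|^2\big)\\
+\sum_a\int\zeta^2(\partial_ag^{il})\,\xi_a\partial_i\xi_l.
\end{multline*}
In the last integral we use
\[ \xi_a\partial_i\xi_l=\tfrac12\partial_i(\xi_a\xi_l)+\tfrac12|\xi|^2(\theta_a\partial_i\theta_l-\theta_l\partial_i\theta_a). \]
We integrate the first term by parts, and absorb the second into the left side by Young's inequality. With \eqref{Eq: tilt} this gives
\begin{equation}\label{Eq: tangential}
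\eps\int_{\Lambda\cap C_r}|\xi|^2(1+|\nabla\theta|^2)\lesssim\beta.
\end{equation}

Where $\xi\ne0$, write $\nu=\cos\vartheta\,\mathbf n+\sin\vartheta\,\nabla\tau$, with $\mathbf n\perp\nabla\tau$ a unit vector and $\cos\vartheta>0$. The vector $\mathbf n$ is a function of the point and of $\theta$, so $|\nabla\mathbf n|\le C(1+|\nabla\theta|)$. For a unit vector $Y$ orthogonal to $\mathbf n$ and $\nabla\tau$, we have
\[ \langle\nabla\nu,Y\rangle=\cos\vartheta\,\langle\nabla\mathbf n,Y\rangle+\sin\vartheta\,\nabla^2\tau(\cdot,Y). \]
These vectors $Y$ span a hyperplane of $T$. So this bounds all entries of $A$ except one diagonal entry, which is determined by the trace. Thus $|A|\le C(1+|H|+|\nabla\theta|)$.

On the part of $\Lambda\cap C_r$ where $\eps|\nabla u|\le\frac14$ we have $b\ge c$. By Lemma \ref{Lem: H} this part has volume at most $C\eps^3$, and on it $(1+|A|)|\nabla u|\le C\eps^{-2}$. On the rest of $\Lambda\cap C_r$ we have $|\nabla u|\le4\eps|\nabla u|^2$. Moreover $|\nabla u|\le C|\xi|$ where $|\nu_t|\le\frac12$. Combining these facts with Lemma \ref{Lem: H} and \eqref{Eq: tangential}, we get
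\begin{equation}\label{Eq: all}
\int_{\Lambda\cap C_r}I\,|\nabla u|\lesssim\beta,\qquad I:=|H|+\tau^2+|\nabla^T\tau|^2+\chi_{\{|\nu_t|\le1/2\}}(1+|A|).
\end{equation}

\smallskip
\noindent{\bf Step 3: the top and bottom sheets.}
By \eqref{Eq: all} and the coarea formula, there is a regular value $s\in(-\frac12,\frac12)$ such that $S=\{u=s\}\cap C_r$ has $\mH^n(S)\le C$ and $\int_SI\lesssim\beta$. We have $|\nabla^T\nu_t|\le C(1+|A|)$. By the coarea formula on $S$, there is a regular value $\lambda\in(\frac14,\frac12)$ of $|\nu_t|$ such that $S'=S\cap\{|\nu_t|>\lambda\}$ has $\mH^{n-1}(\partial S'\cap C_r)\lesssim\beta$.

The projection $S\to B_r$ is proper. So the image $\Gamma$ of $\partial S'\cap C_r$ is relatively closed in $B_r$, and $\mH^{n-1}(\Gamma)\lesssim\beta$. Over $B_r\setminus\Gamma$, the surface $S'$ is locally a finite union of disjoint smooth graphs with bounded slope. Let $N(x)$ be their number, and let $v^+$ and $v^-$ be the top and the bottom one. Put $v^\pm=f$ where $N=0$. From $\int_SI\lesssim\beta$ we get
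\begin{equation}\label{Eq: sheets}
\int_{B_r\setminus\Gamma}|\mathcal M(v^\pm)|+|v^\pm-f|^2+|\nabla(v^\pm-f)|^2\lesssim\beta.
\end{equation}

Orient $S'$ by the projection. By Stokes' theorem, the total variation of $N$ in $B_r$ is at most $C\mH^{n-1}(\partial S'\cap C_r)$. By the Poincar\'e inequality, an integer median $\bar N$ of $N$ satisfies
\begin{equation}\label{Eq: N}
\int_{B_r}|N-\bar N|\lesssim\beta.
\end{equation}
The area bound gives $\bar N\le C$. By Lemma \ref{Lem: lines}(a) we have $N\ge N_\eta$. Fixing $\eta$ small in Lemma \ref{Lem: lines}(d), we conclude that $\bar N\ge m\ge2$. This proves (i).

If $N(x)\ge1$ and $D(x)<c_{1/3}$, then all components of $\Lambda$ over $x$ are clean, and so $|h^\pm(x)-v^\pm(x)|\le C\eps$. By \eqref{Eq: D} and \eqref{Eq: N}, the remaining $x$ have measure $\lesssim\beta$. Hence
\begin{equation}\label{Eq: h and v}
\|h^\pm-v^\pm\|_{L^1(B_r)}\lesssim\beta.
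\end{equation}

\smallskip
\noindent{\bf Step 4: linearization.}
Let $P$ be a bounded vector field with compact support in $B_r$, which is $C^1$ off $\Gamma$ with integrable divergence. Covering $\Gamma\cap\spt P$ by small balls and applying the divergence theorem outside them, we find
\[ \Big|\int_{B_r\setminus\Gamma}\Div P\Big|\le C\,\mH^{n-1}(\Gamma)\sup|P|. \]
Let $v=v^\pm$ and $\varphi\in C_c^\infty(B_r)$. Denote by $[\,\cdot\,]$ the value at $v$ minus the value at $f$. Taking $P=\varphi[F_q]$ and using \eqref{Eq: sheets}, we get
\[ \Big|\int_{B_r\setminus\Gamma}[F_q]\cdot\nabla\varphi+[F_v]\,\varphi\Big|\lesssim\beta\sup|\varphi|. \]
Expand both brackets to first order at $f$. Since $\nabla v$ is bounded, the remainders are quadratic, and they are controlled by \eqref{Eq: sheets}. Then integrate by parts once more, with $P=(v-f)(F_{qq}\nabla\varphi+F_{qv}\varphi)$ and coefficients evaluated at $f$. The result is
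\[ \Big|\int_{B_r}(v-f)\,\mathcal L_f\varphi\Big|\lesssim\beta\|\varphi\|_{C^1}. \]

By the Hahn--Banach theorem, this linear functional of $\varphi$ extends to $C^1(\overline{B_r})$ with norm $\lesssim\beta$. Compose the extension with the solution operator $L^{2n}(B_r)\to C^1(\overline{B_r})$ of the Dirichlet problem for $\mathcal L_f$. The composition is represented by a function $\omega$ with $\|\omega\|_{L^1}\lesssim\beta$. Then $v-f-\omega$ is a distributional, hence smooth, solution of $\mathcal L_fw=0$. Using \eqref{Eq: sheets} and \eqref{Eq: h and v}, we have found solutions $w^\pm$ with
\begin{equation}\label{Eq: w}
\|h^\pm-f-w^\pm\|_{L^1(B_r)}\lesssim\beta,\qquad\|w^\pm\|_{L^1(B_r)}\lesssim\beta^{1/2}.
\end{equation}

Put $w=w^+-w^-$. Then $\|h-w\|_{L^1(B_r)}\lesssim\beta$. Since $h\ge0$, the negative part of $w$ is a subsolution with $L^1$ norm $\lesssim\beta$. So it is $\lesssim\beta$ pointwise on $B_{r-\rho}$. The solution on $B_r$ with boundary value $1$ lies between $\frac12$ and $2$. Adding a multiple $\lesssim\beta$ of it therefore makes $w$ non-negative on $B_{r-\rho}$. Harnack chains of length $O(\log\frac1\rho)$ starting in $B_{1/2}$ now give $\sup_{B_{r-2\rho}}|w|\lesssim\beta+\gamma$. This proves (ii).

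\smallskip
\noindent{\bf Step 5: the new graph.}
By interior estimates, $\|w^-\|_{C^{5,1/2}}\lesssim\beta^{1/2}$ on $B_{R-4\rho}$. Since $\mathcal M(f)=0$ and $\mathcal L_fw^-=0$, it follows that $\|\mathcal M(f+w^-)\|_{C^{3,1/2}}\lesssim\beta$ there. The inverse function theorem gives a solution of $\mathcal M(f')=0$ on this ball with $\|f'-f-w^-\|_{C^{5,1/2}}\lesssim\beta$. By \eqref{Eq: w} and (ii),
\[ \|h^\pm-f'\|_{L^1(B_{R-4\rho})}\lesssim\beta+\gamma. \]

On $\Lambda\cap C_{R-4\rho}$ we have $|t-f'|\lesssim\beta^\alpha$ by \eqref{Eq: height}. We also have $|t-f'|\le|h^+-f'|+|h^--f'|\le C$. By Lemma \ref{Lem: lines}, the length of $\Lambda$ over $x$ is at most $C\eps(N+D)\le C\eps(1+|N-\bar N|+D)$. Using \eqref{Eq: D} and \eqref{Eq: N}, we conclude that
\[ \frac1\eps\int_{\Lambda\cap C_{R-4\rho}}(t-f')^2\lesssim\beta^\alpha(\beta+\gamma). \]
Finally apply \eqref{Eq: tail} to $\psi=\zeta\,(t-f')^2$, where $\zeta$ is a cut-off supported in $B_{R-4\rho}\times(-2,2)$ and equal to $1$ on $C_{R-5\rho}$. Since $\eps\le\beta$, this proves (iii).
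\end{proof}

\subsection{Proof of Theorem \ref{Thm: Jacobi}}

\begin{proof}[Proof of Theorem \ref{Thm: Jacobi}]
By (A1), $\mE(0,2)\to0$. We first show that
\begin{equation}\label{Eq: gap}
h/\eps\to\infty\ \text{ in measure on } B_1,\qquad\text{and hence}\qquad\eps=o(\gamma).
\end{equation}
Fix $\eta<\frac13$. We apply Proposition \ref{Prop: step}(i) with $f=0$, and Lemma \ref{Lem: lines}(b)(c). For $x\in B_1$ outside a set of measure $o(1)$, all components of $\Lambda_\eta$ over $x$ are clean, and there are at least two of them. So $p$ falls from $\frac13$ to $\eta$ somewhere between $h^-(x)$ and $h^+(x)$. Since $\eps|\nabla p|\le4p$ on $\Lambda_\eta$, we get $h(x)\ge\frac\eps4\log\frac1{3\eta}$. As $\eta$ is arbitrary, \eqref{Eq: gap} follows.

Next we iterate Proposition \ref{Prop: step}(iii). We start from $(0,2)$, use $\rho_i=2^{-i}/100$ at step $i\ge0$, and stop as soon as the excess $\mE_i$ is at most $\gamma$. Before that, $\eps\le\gamma<\mE_i$, so
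\[ \mE_{i+1}\le C\,2^{i\kappa}\,\mE_i^{1+\alpha}. \]
Since $\mE_0\to0$, induction gives $\mE_i\le\mE_0^{(1+\alpha/2)^i}$ for all large $j$. This decay has three consequences. The smallness hypothesis holds at each step. The changes of the graph sum to $o(1)$ in $C^{5,1/2}$, and the radii stay above $1.9$, so all pairs are admissible. And the iteration stops, because $\gamma>0$.

We now have an admissible pair with excess at most $\gamma$. One more step, with $\rho=\frac1{100}$, gives an admissible $(f,R)$ with $\|f\|_{C^{5,1/2}}\to0$ and $\mE(f,R)\le C\gamma^{1+\alpha}$. Apply Proposition \ref{Prop: step}(ii) to this pair. On $B_{3/2}$ we get a solution of $\mathcal L_fw=0$ with
\[ \sup|w|\le C\gamma,\qquad\|h-w\|_{L^1}\le C(\gamma^{1+\alpha}+\eps)=o(\gamma). \]
Hence a subsequence of $h/\gamma$ converges in $L^1(B_1)$ to a solution $\phi\ge0$ of $L_\Sigma\phi=0$. By \eqref{Eq: gap}, $\int_{B_{1/2}}\phi=1$. So $\phi>0$ by the strong maximum principle.

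The value of $h$ at a point of $\Sigma$ is the diameter of the intersection of $\Lambda$ with a short normal segment. So, up to the fixed scaling, it does not depend on the chart for large $j$. Cover $\Sigma$ by countably many of the discs $B_1$ and take a diagonal subsequence. On the overlap of two discs, the two limits differ by a positive constant factor, which is the limit of the ratio of the normalizing constants. Since $\Sigma$ is connected, the normalization of one disc works for all of them. The resulting limit is a positive solution on $\Sigma$.
\end{proof}

For closed components we also need to exclude strict stability. A stronger statement of this kind is due to Guaraco--Marques--Neves \cite{GMN}. In our situation there is a short proof.

\begin{proposition}\label{Prop: not strict}
In the setting of Theorem \ref{Thm: Jacobi}, suppose $\Sigma$ lies in a compact component $\Sigma'$ of $\reg V$. Then the first eigenvalue $\lambda_1$ of $-L_{\Sigma'}$ is not positive.
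\end{proposition}

\begin{proof}
Suppose $\lambda_1>0$. Let $\psi$ be the logarithm of a positive first eigenfunction, extended constantly along normal segments. With $P=|A|^2+\Ric(\nu,\nu)$, we have $\Delta_{\Sigma'}\psi+|\nabla\psi|^2+P=-\lambda_1$ on $\Sigma'$. A local signed distance $t$ satisfies $\Delta t=-Pt+O(t^2)$.

The vector field $Z=t\nabla t-t^2\nabla\psi$ is well defined near $\Sigma'$. For any $n$-plane $T$, with $q=|\nabla^Tt|$, we compute
\[ \Div_TZ\ge q^2-2|t|q|\nabla\psi|+t^2(|\nabla\psi|^2+\lambda_1)-C|t|(q^2+t^2). \]
Thus $\Div_TZ\ge ct^2$ and $0\le\Div Z\le2$ in a thin tube around $\Sigma'$ which meets no other part of $\spt\|V\|$. Cut $Z$ off inside this tube and apply \eqref{Eq: stress}. The cut-off errors are supported away from $\spt\|V\|$, so they are $O(\eps^2)$ by \eqref{Eq: tail}. Lemma \ref{Lem: Modica} then gives $\int t^2\,\eps|\nabla u|^2\le C\eps^2$ over a fixed neighborhood of $\Sigma'$.

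On the other hand, for $x\in B_1$ outside a set of measure $o(1)$, both $h^+(x)$ and $h^-(x)$ are endpoints of clean components of $\Lambda$. Each of these has length at most $C\eps$ and carries $\int\eps|\nabla u|^2dt\ge c$. By \eqref{Eq: gap}, $\eps^{-2}\int t^2\,\eps|\nabla u|^2\to\infty$. This is a contradiction.
\end{proof}

\section{$G$-index estimates}\label{Sec: index}

\begin{proof}[Proof of Theorem \ref{Thm: upper}]
Take $\eps_j\to0$ and the solutions $u_j$ of Proposition \ref{Prop: solutions}. Let $V$ and $\mY$ be given by Theorem \ref{Thm: compactness}. Then (i) and (ii) hold, and $\|V\|(M)=L$ by \eqref{Eq: widths} and (A1).

Assume $\Cohom(G)\ge3$, so that $\dim\sing V\le n-7$. By the constancy theorem the multiplicity is constant on each $\Sigma_i$. If $m_i=1$, then by (A1) the $G$-function $u_\infty$ changes sign across $\Sigma_i$. The unit normal pointing into $\{u_\infty=1\}$ is $G$-invariant. This proves (iii).

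Let $\Sigma'$ be a component of $\reg V$ of multiplicity at least two. The set $\mY\cap\Sigma'$ is a finite union of closed submanifolds of codimension at least two in $\Sigma'$. So it has zero capacity, and $\Sigma'\setminus\mY$ is connected. Theorem \ref{Thm: Jacobi} gives a positive solution of $L_{\Sigma'}\phi=0$ on $\Sigma'\setminus\mY$. Hence $-L_{\Sigma'}\ge0$ on $\Sigma'\setminus\mY$, and therefore on $\Sigma'$. If $\Sigma'$ is closed, Proposition \ref{Prop: not strict} shows that $\lambda_1=0$. The first eigenfunction then lifts to a positive Jacobi field on the two-sided double cover. This proves (iv).

By (iv), the $G$-components with $m_i\ge2$ have $G$-index zero. Thus
\[ \sum_im_i\Index_G(\Sigma_i)=\sum_i\Index_G(\Sigma_i)\le\Index_G(V)\le k. \]
Finally, $\mH^{n-2}(\sing V)=0$ and $\|V\|(B_r)\le Cr^n$. So there are cut-offs $\zeta\in C_c^\infty(\Sigma')$ which tend to $1$ with $\int|\nabla\zeta|^2\to0$. Then $-L_{\Sigma'}\ge0$ gives $\int_{\Sigma'}\Ric(\nu,\nu)\le0$. This is impossible if $\Ric_M>0$, which proves (v).
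\end{proof}

\begin{theorem}\label{Thm: lower}
Let $\Cohom(G)\ge3$, $k\geq1$ and $L=\omega_k^G(M)$. The varifold $V$ in Theorem \ref{Thm: upper} can be chosen so that the following hold.
\begin{itemize}
\item[(i)] If $V$ is a closed smooth hypersurface $\Sigma$ with multiplicity one, then
\[ \Index_G(\Sigma)\le k\le\Index_G(\Sigma)+\Nul(\Sigma). \]
\item[(ii)] If the metric is $G$-bumpy and $\sing V=\emptyset$, then $V$ has multiplicity one and $\Index_G(V)=k$.
\end{itemize}
\end{theorem}

\begin{proof}
The solutions $u_j$ at the level $c_{k,\eps_j}$ satisfy $\Index_G(u_j)+\Nul_G(u_j)\ge k$. So there is a $k$-dimensional space $\mathcal U_j$ of $G$-functions on which $Q_{u_j}\le0$.

Assume the hypothesis of (i). The group $G$ acts on the span of the negative eigenfields of $\Sigma$, and averaging over $G$ projects this space onto its $G$-invariant part. The kernel $\mathcal K$ of this projection has dimension $\Index(\Sigma)-\Index_G(\Sigma)$.

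Extend each $Z\in\mathcal K$ by parallel transport along normal segments, with a fixed cut-off in the distance. This extension is linear, commutes with $G$, and has $\nabla_\nu Z=0$ on $\Sigma$. By \eqref{Eq: second variation}, $Q_{u_j}(\langle Z,\nabla u_j\rangle)$ is negative definite on $\mathcal K$ for large $j$.

The functions $\langle Z,\nabla u_j\rangle$ have zero average over $G$. So they are orthogonal to $\mathcal U_j$, both in $L^2$ and for $Q_{u_j}$. Hence $Q_{u_j}\le0$ on the direct sum, and (A4) gives
\[ k+\Index(\Sigma)-\Index_G(\Sigma)\le\Index(u_j)+\Nul(u_j)\le\Index(\Sigma)+\Nul(\Sigma). \]
Together with Theorem \ref{Thm: upper}(i), this proves (i).

In (ii) every $\Sigma_i$ is closed. By Theorem \ref{Thm: upper}(iv) and $G$-bumpiness, all $m_i=1$. The nullity of the support vanishes as well, so (i) gives $\Index_G(V)=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: equality}]
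The set $\sing V$ is $G$-invariant and has dimension at most $n-7$. Under \eqref{Eq: codim} every orbit has dimension at least $n-6$, so $\sing V=\emptyset$. Now apply Theorem \ref{Thm: lower}(ii) and Theorem \ref{Thm: upper}(iii).
\end{proof}

\appendix
\section{$G$-invariant singular foliations}

Part (iii) of the next lemma is a qualitative equivariant form of Guth's width-volume inequality \cite{Guth}.

\begin{lemma}\label{Lem: foliation}
Let $\Cohom(G)\ge2$. There are smooth $G$-functions $f_0,\hat f$ and an open interval $J\ni0$ such that, for $\lambda\in J$, the functions $f_\lambda=f_0+\lambda\hat f$ and their level sets $S_{\lambda,s}=\{f_\lambda=s\}$ have the following properties.
\begin{itemize}
\item[(i)] The critical set of $f_\lambda$ is $\mH^n$-null. The area measures of $S_{\lambda,s}$ are finite and weakly continuous in $(\lambda,s)$.
\item[(ii)] $\mH^n(S_{\lambda,s}\cap S_{\lambda',s'})=0$ if $\lambda\neq\lambda'$. If $U$ has finite perimeter, then for all but countably many $\lambda$ we have $\mH^n(\partial^*U\cap S_{\lambda,s})=0$ for every $s$.
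\item[(iii)] Given $B,\delta>0$, there is $v>0$ with the following property. If $\zeta:M\to[0,1]$ is smooth, $\int\zeta<v$ and $\int|\nabla\zeta|\le B$, then $\sup_s\int_{S_{\lambda,s}}\zeta<\delta$ for all $\lambda$ in a non-empty open subset of $J$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite{Wasserman}, there is a $G$-function $f_0$ with finitely many critical orbits, each non-degenerate in the normal directions. Its Hessian has rank at least two at each critical point.

We first choose $\hat f$ so that every fiber of $\Psi=(f_0,\hat f):M\to\R^2$ is $\mH^n$-null. Let $d=\Cohom(G)$. Near a principal orbit which is not critical, $M/G$ has coordinates $y_1=f_0,y_2,\dots,y_d$. We require that $\partial_2\hat f,\dots,\partial_2^{d+1}\hat f$ have no common zero. On a compact coordinate ball this is an open condition. It is also dense, since it holds after adding $\sum_{i=1}^{d+1}c_iy_2^i$ for almost every $c\in\R^{d+1}$. By Baire's theorem, some $\hat f$ satisfies it on countably many such balls which cover all these orbits.

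Over these balls, each fiber of $\Psi$ meets each $y_2$-line in a discrete set, so it is $\mH^n$-null. The remaining points lie in the critical orbits or in the non-principal strata. These strata are submanifolds of dimension at most $n$ to which $\nabla f_0$ is tangent. So they meet each level set of $f_0$ in an $\mH^n$-null set.

(i) Choose $J$ so small that the Hessian of $f_\lambda$ has rank at least two at its critical points. The critical set then lies locally in a submanifold of codimension two. Near each point there are coordinates in which either all $\partial_if_\lambda$ or all $\partial_i^2f_\lambda$ are non-zero. So each coordinate line meets each level set at most twice. This gives $\mH^n(S_{\lambda,s}\cap B_r)\le Cr^n$, locally uniformly in $\lambda$. Hence the level sets have uniformly small area near the critical set. Away from it, continuity follows from the implicit function theorem.

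(ii) The sets $S_{\lambda,s}$ are the preimages under $\Psi$ of lines, whose direction is determined by $\lambda$. This gives the first claim. A finite measure on $\R^2$ without atoms charges only countably many lines. Applying this to the push-forward of the perimeter measure of $U$ gives the second claim.

(iii) The set of such $\lambda$ is open by (i). Suppose it is empty for a sequence $\zeta_j$ with $\int\zeta_j\to0$ and $\int|\nabla\zeta_j|\le B$. We may assume that the measures $|\nabla\zeta_j|\,d\mathrm{Vol}$ converge to some $\mu$. Choose $\lambda$ so that the non-atomic part of $\Psi_\#\mu$ charges no line of the corresponding direction. Along a subsequence there are $s_j\to s$ with $\int_{S_{\lambda,s_j}}\zeta_j\ge\delta$.

The restriction of $\mu$ to $S_{\lambda,s}$ is carried by countably many fibers of $\Psi$, hence by an $\mH^n$-null set. So there is a smooth $\varphi:M\to[0,1]$, vanishing near the critical set of $f_\lambda$, with $\int\varphi\,d\mu<\delta/3$ and $\int_{S_{\lambda,s}}(1-\varphi)<\delta/3$. The divergence theorem for $\zeta_j\varphi\nabla f_\lambda/|\nabla f_\lambda|$ on $\{f_\lambda<s_j\}$ gives
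\[ \int_{S_{\lambda,s_j}}\varphi\zeta_j\le\int_M\varphi|\nabla\zeta_j|+C\int_M\zeta_j. \]
With (i), this yields $\limsup_j\int_{S_{\lambda,s_j}}\zeta_j\le2\delta/3$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} D. Bakry and M. Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996).

\bibitem{Bellettini} C. Bellettini, \emph{Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{CGM} R. Caju, P. Gaspar and J. Marx-Kuo, \emph{Equivariant Allen--Cahn solutions and the existence of cohomogeneity $2$ minimal surfaces}, arXiv:2607.21789.

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

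\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).

\bibitem{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).

\bibitem{FS} E. Florit-Simon and J. Serra, \emph{On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, arXiv:2509.02739.

\bibitem{Franz} G. Franz, \emph{Equivariant index bound for min-max free boundary minimal surfaces}, arXiv:2110.01020.

\bibitem{Gaspar} P. Gaspar, \emph{The second inner variation of energy and the Morse index of limit interfaces}, J. Geom. Anal. 30 (2020).

\bibitem{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Gh} N. Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge University Press, 1993.

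\bibitem{Guaraco} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem{GMN} M. A. M. Guaraco, F. C. Marques and A. Neves, \emph{Multiplicity one and strictly stable Allen--Cahn minimal hypersurfaces}, preprint, 2019.

\bibitem{Guth} L. Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. 17 (2007).

\bibitem{Hiesmayr} F. Hiesmayr, \emph{Spectrum and index of two-sided Allen--Cahn minimal hypersurfaces}, Comm. Partial Differential Equations 43 (2018).

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000).

\bibitem{Ketover} D. Ketover, \emph{Equivariant min-max theory}, preprint, 2016.

\bibitem{Le} N. Q. Le, \emph{On the second inner variation of the Allen--Cahn functional and its applications}, Indiana Univ. Math. J. 60 (2011).

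\bibitem{Li} Y. Li, \emph{An improved Morse index bound of min-max minimal hypersurfaces}, Calc. Var. Partial Differential Equations 62 (2023).

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

\bibitem{Liu} Z. Liu, \emph{The existence of embedded $G$-invariant minimal hypersurface}, arXiv:1812.02315.

\bibitem{MN16} F. C. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).

\bibitem{MN21} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces}, Adv. Math. 378 (2021).

\bibitem{MSS} J. Marx-Kuo, L. Sarnataro and D. Stryker, \emph{Index, intersections, and multiplicity of min-max geodesics}, arXiv:2410.02580.

\bibitem{Modica} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).

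\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).

\bibitem{W22} T. Wang, \emph{Min-max theory for $G$-invariant minimal hypersurfaces}, arXiv:2009.10995.

\bibitem{Windex} T. Wang, \emph{Equivariant Morse index of min-max $G$-invariant minimal hypersurfaces}, arXiv:2210.07638.

\bibitem{WRic} T. Wang, \emph{Equivariant min-max hypersurface in $G$-manifolds with positive Ricci curvature}, arXiv:2304.03656.

\bibitem{W26} T. Wang, \emph{Multiplicity one for equivariant min-max theory in prescribed homology classes}, arXiv:2601.09884.

\bibitem{Wasserman} A. G. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969).

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

\bibitem{Zhou} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).

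\end{thebibliography}

\end{document}
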